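\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\rH}{\mathrm{H}}
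\newcommand{\sT}{\mathsf{T}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Tate--Shafarevich groups of Rankin--Selberg convolutions]
{Finiteness of Tate--Shafarevich groups for Rankin--Selberg convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be newforms of different weights and arbitrary levels, one of which has weight at least $2$ and no complex multiplication. We prove that the Bloch--Kato Selmer group of $f\otimes g$, summed over all primes, is finite at every critical integer where $L(f\otimes g,s)\neq 0$. In particular, the Tate--Shafarevich group is finite at every noncentral critical integer.
\end{abstract}

\maketitle
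\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In \cite{BK}, Bloch and Kato attached a Tate--Shafarevich group to a motive, and conjectured that it is finite. This is a statement about all primes at once, so it cannot be reached by an argument that leaves out an infinite set of primes. For the motive of a single newform, at a critical value which is not zero, it was proved by Kato \cite[Thm.~14.2]{Kato}.

In this paper we prove the corresponding theorem for the Rankin--Selberg convolution of two newforms.

\subsection{Main results}

Let $f$ and $g$ be cuspidal newforms of weights $k>k'\geq 1$, levels $N_f,N_g$, and characters $\epsilon_f,\epsilon_g$. Let $F$ be a number field containing their Fourier coefficients. For a prime $\mathfrak{P}$ of $F$ above $p$, let $V_f$ and $V_g$ be the associated $F_\mathfrak{P}$-linear Galois representations, normalised so that a geometric Frobenius at $\ell\nmid pN_f$ has trace $a_\ell(f)$ on $V_f$, and likewise for $g$. The critical integers for $L(f\otimes g,s)$ are those with
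\[
k'\leq s\leq k-1,
\]
and the centre of the functional equation is $(k+k'-1)/2$. For a critical $s$, choose a $G_\bQ$-stable lattice $T_\mathfrak{P}$ in $V_\mathfrak{P}=V_f\otimes V_g(s)$ for each $\mathfrak{P}$, and put
\[
\Sel(f\otimes g,s):=\bigoplus_{\mathfrak{P}}\rH^1_f(\bQ,V_\mathfrak{P}/T_\mathfrak{P}).
\]
The Tate--Shafarevich group is the quotient of $\Sel(f\otimes g,s)$ by its maximal divisible subgroup. The conjectures of \cite{BK} include the following.

\begin{conj}[Bloch--Kato]\label{conj}
If $L(f\otimes g,s)\neq 0$, then $\Sel(f\otimes g,s)$ is finite.
\end{conj}

\begin{thmintro}\label{thmA}
Let $f$ and $g$ be newforms of weights $k>k'\geq 1$, and let $s$ be a critical integer. Suppose
\begin{itemize}
\item at least one of $f,g$ has weight $\geq 2$ and no complex multiplication;
\item $L(f\otimes g,s)\neq 0$.
\end{itemize}
Then Conjecture~\ref{conj} holds: $\rH^1_f(\bQ,V_\mathfrak{P}/T_\mathfrak{P})$ is finite for every $\mathfrak{P}$, and zero for all but finitely many $\mathfrak{P}$.
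\end{thmintro}

\subsection{Strategy of the proof}

The Beilinson--Flach classes of \cite{LLZ,KLZ} are defined at noncritical twists, and are usually moved to the critical range along $p$-adic families through $f$ and $g$. For Theorem~\ref{thmA} this causes two problems:
\begin{itemize}
\item[(1)] At some primes there are no suitable families. At good primes one usually assumes that the Hecke polynomials have distinct roots, which in general is not known for all large $p$.
\item[(2)] At nonordinary primes the classes have denominators, while the vanishing of a Selmer group is sensitive to a single power of $\mathfrak{P}$.
\end{itemize}

For (1), we do not deform either form. Let $\cA_{-k'}$ be the sheaf of analytic functions, homogeneous of degree $-k'$, on a ball in the Tate module of the universal elliptic curve over a modular curve $Y$. In \S\ref{sec:eigen} we use an overconvergent primitive of $g$ to construct an embedding
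\[
V_g(k'-1)\hookrightarrow\rH^1(Y_{\overline{\bQ}},\cA_{-k'}).
\]
Integrating its derivatives against the measure defined by Siegel units gives classes directly in the critical range. We compute their dual exponentials in \S\ref{sec:BF}, near a cusp at which the Hodge--Tate period does not vanish on the ball. There $\cA_{-k'}$ behaves like the period sheaf $\cO\bB_{\rm dR}$, and the calculation is short.

For (2), we do not estimate any denominators. The descent in \S\ref{sec:descent} is unchanged when all the classes are multiplied by a constant. It needs only the integrality of the \emph{ratios} of their dual exponentials, which can be checked on modular forms of level prime to $p$. It rests on the fact that the tame height pairing of conductor $\ell$ is determined by the Frobenius at $\ell$ in a Heisenberg extension, and so can be prescribed using Chebotarev's theorem.

\subsection{Applications}

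Away from the centre, the hypothesis on the $L$-value is automatic.

\begin{corintro}\label{corB}
Let $f$ and $g$ be newforms of weights $k>k'\geq 1$, at least one of which has weight $\geq2$ and no complex multiplication. Then the Selmer and Tate--Shafarevich groups of $f\otimes g$ are finite at every noncentral critical integer. If $k\equiv k'\pmod 2$, they are finite at every critical integer.
\end{corintro}

Taking one of the forms to be a theta series gives the following.

\begin{corintro}\label{corC}
Let $f$ be a newform of weight $\geq 2$ without complex multiplication, and let $\psi$ be an algebraic Hecke character of an imaginary quadratic field $\mathcal{K}$. If $L(f/\mathcal{K},\psi,s)$ is a nonzero critical value, then
\[
\bigoplus_\mathfrak{P}\rH^1_f\bigl(\mathcal{K},T_f\otimes\psi(s)\otimes\bQ_p/\bZ_p\bigr)
\]
is finite, where $T_f\subset V_f$ is any stable lattice.
\end{corintro}

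\subsection{Relation to prior work}

Bertolini--Darmon--Rotger \cite{BDR} used Beilinson--Flach elements to bound Mordell--Weil groups in weights $(2,1)$. Building on the Euler system of Lei--Loeffler--Zerbes \cite{LLZ}, Kings--Loeffler--Zerbes \cite[Thm.~11.7.3]{KLZ} proved the finiteness of the $\mathfrak{P}$-part of the Selmer group when $p\geq5$ is a good prime at which both forms are ordinary and $p$-distinguished, under a big image hypothesis. Loeffler--Zerbes \cite{LZ} extended this to nonordinary good primes, under regularity hypotheses at $p$.

The closest earlier work is that of Burungale--Sangiovanni Vincentelli \cite{BSV1,BSV2}. They take $g$ to be a theta series and $p$ an odd prime split in its CM field, and they prove the vanishing of the rational Selmer group at the two ends of the critical range, with no condition on $f$ at $p$. Their classes are also cup products of an Eisenstein class with a class attached to $g$, and their reciprocity law is also proved near a cusp, following Kato \cite{Kato} and Colmez \cite{Colmez}. Their class attached to $g$ comes from an ordinary CM family. Each of the results above on Selmer groups concerns one prime at a time, and none is known to apply to all large primes.

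The passage from overconvergent forms to cohomology classes in \S\ref{subsec:construction} is a variant of constructions of Howe \cite{Howe} and Pan \cite{Pan1}; see also \cite{CHJ,RC}. Lemma~\ref{lem:nonzero} is a local counterpart of Pan's calculation of the Fontaine operator \cite{Pan2}. The norm relation in \S\ref{subsec:norm} is that of \cite{LLZ}, with other coefficients. Tame height pairings are due to Mazur--Tate \cite{MT}, and we use their description by Bockstein maps as in \cite{Nek}. For other Euler system arguments that avoid a big image hypothesis, see \cite{HR}.

\subsection{Remarks on the hypotheses}

\begin{enumerate}
\item If $k=k'$ there are no critical integers.
\item The first hypothesis of Theorem~\ref{thmA} is used only in Lemma~\ref{lem:galois}(i),(ii).
\item The levels and characters are arbitrary. The primes $p=2,3$, the primes of bad reduction, and the residually reducible primes are all included.
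\item We obtain no formula for the order of the Selmer group.
\end{enumerate}

\section{Preliminaries}

Until \S\ref{sec:proof} we keep the hypotheses of Theorem~\ref{thmA}, assume that $2s\geq k+k'-1$, and put
\[
j=s-k',\qquad j'=k-1-s,\qquad b=2s+2-k-k'.
\]
Thus $j,j'\geq0$, $b\geq 1$, and $j=j'+b-1$. Fix an embedding $\overline{\bQ}\hookrightarrow C=\mathbf{C}_p$ inducing $\mathfrak{P}$. Put $L=F_\mathfrak{P}$, with ring of integers $\scO$, uniformiser $\varpi$, and residue field $\bF$. We write $K$ for a finite extension of $L$ in $C$, enlarged when necessary. Tensor products of $L$-vector spaces with period rings are taken over $L$. The cyclotomic character is $\chi$, and ``almost all'' means all but finitely many.

\subsection{Galois representations}

Write $V=V_\mathfrak{P}$, $T=T_\mathfrak{P}$, $\bar T=T/\varpi$, and let $V^\dagger=V^*(1)$, $T^\dagger$, $\bar T^\dagger$ be the Kummer duals. Let $\bQ^{\rm rad}$ be the field generated by all roots of all rational numbers.

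\begin{lem}\label{lem:galois}\hfill
\begin{itemize}
\item[(i)] $V$ is absolutely irreducible, and some $\tau_0\in G_{\bQ^{\rm rad}}$ has $\det(\tau_0-1\,|\,V)\neq 0$. The Lie algebra $\mathfrak{g}$ of the image of $G_\bQ$ on $V\oplus\bQ_p(1)$ satisfies $\rH^1(\mathfrak{g},V)=\rH^1(\mathfrak{g},V^\dagger)=0$.
\item[(ii)] For almost all $\mathfrak{P}$, the module $\bar T$ is absolutely irreducible, some $\tau_0\in G_{\bQ^{\rm rad}}$ acts on it as $-1$, and every equivariant pairing $\bar T\times\bar T\to\bF(1)$ is alternating.
\item[(iii)] We have $\rH^1_f(\bQ_v,V)=0$ for $v\neq p$, $\rH^0(\bQ_p,V)=0$, and the kernel of $\exp^*$ on $\rH^1(\bQ_p,V^\dagger)$ is $\rH^1_f(\bQ_p,V^\dagger)$. For each fixed prime $v$, we have $\rH^0(\bQ_v,\bar T)=0$ for almost all $\mathfrak{P}$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\{f,g\}=\{h,h'\}$ with $h$ of weight $\geq 2$ and without CM.

(i) The Zariski closure of the Galois image in ${\rm GL}(V_h)\times{\rm GL}(V_{h'})\times\mathbf{G}_m$ contains ${\rm SL}_2\times1\times1$. Otherwise, by \cite{Ribet} and Goursat's lemma, ${\rm ad}^0V_h$ and ${\rm ad}^0V_{h'}$ would be isomorphic on an open subgroup, and their Hodge--Tate weights differ. This gives irreducibility. It also gives $\tau_0$, since $\bQ^{\rm rad}/\bQ$ is solvable. Finally, $\mathfrak{g}$ is reductive, and $V,V^\dagger$ are semisimple $\mathfrak{g}$-modules without invariants, so they have no cohomology.

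(ii) For almost all $\mathfrak{P}$, the representation $\bar\rho_{h'}$ is absolutely irreducible, and $\bar\rho_h(G_{\bQ^{\rm ab}})$ is conjugate to ${\rm SL}_2(\bF')$ for a subfield $\bF'$ of $\bF$ \cite{Ribet}. Let $G'$ be the kernel of $\bar\rho_{h'}$ on $G_{\bQ^{\rm ab}}$. Then $\bar\rho_h(G')$ is either central or all of ${\rm SL}_2(\bF')$. In the first case, Dickson's classification shows that the two projective representations agree up to a field automorphism on $G_{\bQ^{\rm ab}}$, and hence on $G_\bQ$. But in weight $w$ the ratio of the two characters of tame inertia at $p$ is $\omega_1^{\pm(w-1)}$ or $\omega_2^{\pm(p-1)(w-1)}$, where $\omega_i$ is a fundamental character of level $i$ \cite[Thms.~2.5, 2.6]{Edi}. So the first case does not occur for $p>2k+1$.

It follows that $\bar T$ is absolutely irreducible, and we may take $\tau_0\in[G',G']$. An equivariant pairing on $\bar T$ is the product of the determinant pairing on $\bar\rho_h$ with a pairing on $\bar\rho_{h'}$, which is symmetric or alternating. If the latter were alternating, the multiplier of the product would be even, whereas $\chi$ is odd.

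(iii) By local-global compatibility and the Ramanujan bound, the eigenvalues of Frobenius on $V^{I_v}$ (or on $\bD_{\rm cris}(V)$ if $v=p$) have absolute value at most $v^{(k+k'-2)/2-s}<1$. Together with \cite[\S3]{BK} this gives the first three claims. For almost all $\mathfrak{P}$, the representations $V_f$ and $V_g$ are minimally ramified at $v$ (see \cite[Prop.~2.2]{DFG}; this is clear in weight one). So the monodromy operator has the same rank on $\bar T$ as on $V$, and $\bar T^{I_v}=T^{I_v}/\varpi$. On this space $\det(1-{\rm Fr}_v)$ is the reduction of a nonzero element of $F$ independent of $\mathfrak{P}$.
\end{proof}

\subsection{Modular curves}

Put $M_0=(35N_fN_g)^3$, and let $M\geq 5$ be its prime-to-$p$ part. Put
\[
g_0=\sum_{(n,M_0)=1}a_n(g)q^n,\qquad g^\flat=\sum_{(n,Mp)=1}a_n(g)q^n,
\]
so that $g_0$ has level $M_0$. Fix $r_0\geq2$ such that $M_0$ and the level of $g^\flat$ divide $Mp^{r_0}$.

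Let $Y_n\cong Y_1(Mp^n)$ be the curve over $\bQ$ classifying triples $(E,P,v_n)$, with $P$ and $v_n$ points of orders $M$ and $p^n$, and let $X_n$ be its compactification. The maps $Y_{n+1}\to Y_n$ fix $P$ and send $v_{n+1}$ to $pv_{n+1}$. Let $\bT$ be the $p$-adic Tate module of the universal curve, and $\omega$ the Hodge bundle.

For a prime $\ell$ put $\sT_\ell=\sum_\phi\phi^*$, where $\phi$ runs over the $\ell$-isogenies from $E$ that are injective on $\langle P+v_n\rangle$. On modular forms, the usual operator $T_\ell$ (or $U_\ell$) is $\ell^{-1}\sT_\ell$. For $d\in(\bZ/M)^\times\times\bZ_p^\times$, the operator $\langle d\rangle$ is induced by multiplication by $d$ on $P$ and on $\bT$; we write $d_p$ for the second component of $d$.

We view nearly holomorphic forms as sections of $\omega^{w-i}\otimes\Sym^i\rH^1_{\rm dR}(E)$. On the Tate curve they are polynomials in one variable $\mathsf{X}$. With $\theta=q\,d/dq$, the Maass--Shimura derivation in weight $w$ is
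\begin{equation}\label{eq:delta}
\delta(h\mathsf{X}^i)=(\theta h)\mathsf{X}^i+(w-i)h\mathsf{X}^{i+1}.
\end{equation}
Hence a form of weight $k$ and degree $\leq k-2$ in $\mathsf{X}$ is congruent modulo the image of $\delta$ to a unique form of degree $0$. We denote this projection by $\Hol$; its denominators divide $(k-2)!$. Formula \eqref{eq:delta} also gives Bol's identity: $\delta^{1-w}h=\theta^{1-w}h$ if $h$ has degree $0$ and weight $w\leq1$.

\subsection{Analytic coefficients}

Let $r\geq r_0$; it will be fixed in \S\ref{subsec:construction}. On $Y_r$ consider the ball
\[
\mathfrak{B}=\{v\in\bT : v\equiv v_r \bmod p^r\}.
\]
Let $(v^0,v^1)$ be a basis of $\bT$ with $v^0\in\mathfrak{B}$. For $i\in\bZ$, let $\cA_i$ be the space of functions on $\mathfrak{B}$ of the form
\[
a(v^0+p^rzv^1)\longmapsto a^i\varphi(z),\qquad a\in1+p^r\bZ_p,\quad z\in\bZ_p,\quad\varphi\in L\langle z\rangle.
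\]
It is independent of the basis, and is a Banach representation of $\pi_1(Y_r)$ with unit ball $\cA_i^+=\scO\langle z\rangle$. Put $H=\rH^1(Y_{r,\overline{\bQ}},\cA_{-k'})$, and let $H[g]$ be the subspace on which
\begin{equation}\label{eq:eigen}
\sT_\ell=\ell^{1-k'}a_\ell(g)\ \ (\ell\nmid Mp),\qquad\sT_\ell=0\ \ (\ell\mid Mp),\qquad\langle d\rangle=d_p^{-k'}\epsilon_g(d).
\end{equation}

\begin{lem}\label{lem:H}\hfill
\begin{itemize}
\item[(i)] $H$ is a Banach space, and $H\hot C\cong\rH^1(X_{r,C},\cA_{-k'}\hot\widehat{\cO})$, where the cohomology is taken on the pro-Kummer-\'etale site.
\item[(ii)] $H[g]$ is a sum of copies of $V_0:=V_g(k'-1)$.
\item[(iii)] ${\rm Hom}_{G_\bQ}(V_0,H)=\rH^1(Y_r,\cA_{-k'}\otimes V_0^*)$.
\end{itemize}
\end{lem}

\begin{proof}
The geometric fundamental group is free on finitely many generators, so $H$ is the cokernel of a coboundary map $\cA_{-k'}\to\cA_{-k'}^{\oplus e}$. The geometric monodromy is open in ${\rm SL}_2(\bZ_p)$, and its Lie algebra contains elements acting as $\partial_z$ and $k'+2z\partial_z$. Since $k'\neq0$, the invariants in $\cA_{-k'}^+/p^n$ are killed by a power of $p$ independent of $n$. The coboundary map is therefore a closed embedding. This shows that $H$ is a Banach space, and gives (iii) by inflation-restriction. Each $\cA_{-k'}^+/p^n$ is a union of finite local systems. Applying the primitive comparison theorem \cite[Thm.~6.2.1]{DLLZ1} to these, passing to the limit and inverting $p$ gives (i).

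For $\ell\nmid Mp$, the geometric Frobenius satisfies ${\rm Fr}_\ell^2-\sT_\ell{\rm Fr}_\ell+\ell\langle\ell\rangle=0$ on $H$. Indeed, $\rH^1$ is right exact on an affine curve, so this follows from the Eichler--Shimura relation with constant coefficients at full level $p^n$. By \eqref{eq:eigen} and Chebotarev's theorem, each $\sigma\in G_\bQ$ satisfies on $H[g]$ its characteristic polynomial on $V_0$. Since $V_0$ is absolutely irreducible, the quotient of $L[G_\bQ]$ by these relations is ${\rm End}(V_0)$ \cite{BLR}. This gives (ii).
\end{proof}

\subsection{Tate annuli}\label{subsec:tate}

Let $U$ be the annulus $|q|=|p|$ over $K$, in a variable $q^{1/e}$. Adjoining all $p$-power roots of $1$ and of $q$ gives an affinoid perfectoid cover, with ring of functions $R_\infty$ and Galois group $\mathcal{G}=N\rtimes\Gamma$. Here $N\cong\bZ_p(1)$, and $\Gamma$ fixes the roots of $q$. These roots give a basis $(e_q,e_\mu)$ of the Tate module of the Tate curve, with
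\[
\sigma e_\mu=\chi(\sigma)e_\mu,\qquad\sigma e_q=e_q+\beta(\sigma)e_\mu.
\]
We write $v=xe_q+ye_\mu$ and $z=y/x$. The function $x$ is $\mathcal{G}$-invariant, and $\sigma z=(z-\beta(\sigma))/\chi(\sigma)$.

A \emph{Tate point} is a prime-to-$p$ level structure on the Tate curve together with a primitive vector $v$. It is \emph{generic} if $x(v)\neq0$. The \emph{canonical} Tate point has $P\in\mu_M$ and $v=e_\mu$. By \emph{shrinking} at a Tate point we mean replacing $\mathfrak{B}$ by a smaller ball $v+p^n\bT$, and $\mathcal{G}$ by a small open subgroup of the same form. Then $U$ is replaced by a finite cover, which maps to $Y_n$.

Let $t=\log[\varepsilon]$ be the cyclotomic period, let $[q]$ be the Teichm\"uller lift of the system of roots of $q$, and put $\bB=\bB_{\rm dR}^+/t^k$. The element $t^{-1}\log(q/[q])$ of $\cO\bB_{\rm dR}$ transforms in the same way as $z$. By \cite[Prop.~6.10]{Sch1}, identifying the two gives an isomorphism on $U$
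\begin{equation}\label{eq:OB}
\cP\otimes\bB\cong\Fil^0\cO\bB_{\rm dR}/\Fil^k,\qquad\cP:=L[z].
\end{equation}
Under it, $h(q)\in\cO(U)$ corresponds to $h([q]e^{tz})$, so that $\partial_z=t\theta$ on $\cO(U)$. The vector $\omega_0=v/x=e_q+ze_\mu$ becomes a generator of the Hodge line. This property characterises \eqref{eq:OB}, which is therefore compatible with isogenies. With $\eta_0=e_\mu/t$ we have $\nabla\omega_0=\eta_0\,dq/q$ and $\nabla\eta_0=0$, and $\mathsf{X}=\eta_0/\omega_0$ in \eqref{eq:delta}.

Let $W$ be a de Rham local system on $U$ whose filtered connection $\bD(W)$ has $\Fil^k=0$. The Poincar\'e lemma and \cite[Prop.~6.16]{Sch1} give
\begin{align}
\rH^2(U,W(1)\otimes\bB)&=\frac{\Fil^0\bD(W)\otimes\Omega^1}{\nabla\Fil^1\bD(W)}\cdot\log\chi,\label{eq:H2}\\
\rH^1(U,W(1)\otimes\bB)&=\Fil^0\bD(W)\otimes\Omega^1\qquad\textrm{if $\Fil^1\bD(W)=0$}.\label{eq:H1}
\end{align}
For $W=L$, the group \eqref{eq:H1} equals $\rH^1(U,\widehat{\cO}(1))$. The map to it from $\rH^1(U,\bZ_p(1))$ has bounded image, and sends the Kummer class of a unit $h$ to $\pm\,{\rm dlog}\,h$. Here and below, $\pm$ denotes a sign that depends only on conventions and on $k,k',s$.

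Suppose now that $W$ is a de Rham local system on a modular curve $Y$ over $K$. A class in $\rH^2(Y,W(1))$ has an image in $\rH^1(K,\rH^1(Y_{\overline{K}},W(1)))$, and hence a dual exponential in $\Fil^0\rH^1_{\rm dR}(Y,\bD(W(1)))$. The de Rham comparison isomorphism is defined by the logarithmic form of the same Poincar\'e lemma \cite{DLLZ2}. Therefore \emph{the restriction of the dual exponential to $U$ is the image of the class in \eqref{eq:H2}}.

\section{Eigenclasses of negative weight}\label{sec:eigen}

\subsection{An overconvergent primitive}

Let $A\equiv1\pmod p$ be the usual Eisenstein series of weight one and level $p$ (level $4$ if $p=2$). Let $Z\subset X_{r_0,K}$ be the part of the ordinary locus where $v_{r_0}$ generates the canonical subgroup. It is an affinoid with irreducible reduction, on which $A$ is invertible and the supremum norm is the norm of the $q$-expansion. Put
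\[
h=\begin{cases}\theta^{1-k'}g^\flat&\textrm{if $k'\geq2$},\\
\frac12(\log\theta)g^\flat-g^\flat\log A&\textrm{if $k'=1$},\end{cases}
\]
where $\varphi(\theta)$ multiplies the coefficient of $q^n$ by $\varphi(n)$. For $k'\geq2$, results like the next one go back to Coleman \cite{Coleman}. Our proof iterates the Gauss--Manin connection, in the manner of \cite{AI,GPRJ}.

\begin{lem}\label{lem:oc}
The series $h$ is an overconvergent form of weight $2-k'$ and character $\epsilon_g$.
\end{lem}

\begin{proof}
The derivation $\partial=A^{-2}\theta$ acts on functions near $Z$. The function
\[
R=\partial^2A/A=A^{-6}\bigl(A\theta^2A-2(\theta A)^2\bigr)
\]
is overconvergent, since the last factor is a Rankin--Cohen bracket. By $q$-expansions, the operators $\partial$, $\partial^p-\partial$ and $R$ on $\cO(Z)$ have norms at most $1$, $|p|$ and $|p|$.

These bounds nearly hold on small neighbourhoods of $Z$. To see this, write $Z=\{|u|\leq1\}$ for a rational function $u$ \cite{FM}, and put $Z_\varrho=\{|u|\leq\varrho\}$. Choose an orthonormal basis $(b_i)$ of $\cO(Z)$ over $K\langle u\rangle$ consisting of overconvergent functions. For $\varrho$ near $1$ it is a basis of $\cO(Z_\varrho)$ over $K\langle u/\varrho\rangle$, and we use the norm $\|\sum c_{in}b_iu^n\|=\max|c_{in}|\varrho^n$. The logarithm of an operator norm is then a supremum of affine functions of $\log\varrho$, hence convex. So its upper limit as $\varrho\to1$ is at most its value at $\varrho=1$.

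Let $\mathcal{R}$ be the Banach space of power series over $\cO(Z_\varrho)$ in two variables $\mathsf{a},\mathsf{b}$, convergent for $|\mathsf{a}-1|\leq|p|^{1/4}$ and $|\mathsf{b}|\leq|p|^{1/2}$. Put
\[
\Theta=\mathsf{a}^2\bigl(\partial+\mathsf{a}\mathsf{b}\,\partial_\mathsf{a}+(R-\mathsf{b}^2)\partial_\mathsf{b}\bigr),\qquad
\mathsf{H}=\mathsf{a}\partial_\mathsf{a},\qquad\mathsf{L}=\mathsf{a}^{-2}\partial_\mathsf{b}.
\]
Then $[\mathsf{H},\Theta]=2\Theta$ and $[\mathsf{L},\Theta]=\mathsf{H}$. The $q$-expansion map with $\mathsf{a}\mapsto A$ and $\mathsf{b}\mapsto\partial A/A$ is continuous, and takes $\Theta$ to $\theta$. For $\varrho$ near $1$ we have $\|\Theta-\partial\|\leq|p|^{1/4}\max(1,\|\partial\|)$, and so $\|\Theta^p-\Theta\|\leq\varrho_1$ for some $\varrho_1<1$. Thus $\varphi(\Theta)$ is defined for every $\varphi$ analytic on $\{|X^p-X|\leq\varrho_1\}$, which is a union of $p$ discs. For $\tilde g=\mathsf{a}^{k'}g^\flat/A^{k'}$ we have
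\[
\mathsf{H}\varphi(\Theta)\tilde g=(k'\varphi+2X\varphi')(\Theta)\tilde g,\qquad
\mathsf{L}\varphi(\Theta)\tilde g=(X\varphi''+k'\varphi')(\Theta)\tilde g,
\]
as one checks for $\varphi=X^n$.

Take $\varphi=0$ on the disc around $0$, and $\varphi=X^{1-k'}$ on the others. Then $\varphi(\Theta)\tilde g$ is killed by $\mathsf{L}$ and $\mathsf{H}-(2-k')$, so it lies in $\mathsf{a}^{2-k'}\cO(Z_\varrho)$. This proves overconvergence for $k'\geq2$. For $k'=1$ it shows that $\varphi(\Theta)\tilde g=\tilde g$. In that case use $\log X$ instead on the discs not containing $0$. Then $\varphi(\Theta)\tilde g-2\tilde g\log\mathsf{a}$ is killed by $\mathsf{L}$ and $\mathsf{H}-1$, and has $q$-expansion $2h$.

Finally, let $n$ tend to $1-k'$ in $\bZ_p\times\bZ/(p-1)$. Then $h$ is the limit of $A^{2-2k'-2n}\theta^ng^\flat$ if $k'\geq2$, and of $(A^{-2n}\theta^ng^\flat-g^\flat)/2n$ if $k'=1$. These are $p$-adic modular forms of weight $2-k'$ and character $\epsilon_g$.
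\end{proof}

\subsection{Construction of the eigenclass}\label{subsec:construction}

Restricting to the canonical Tate point and evaluating at $e_\mu$ gives a continuous map $H\hot C\to\rH^1(U_C,\widehat{\cO})\cong\cO(U_C)$. Let $a_1:H\hot C\to C$ be the coefficient of $q$ in this map.

\begin{prop}\label{prop:exist}
If $r$ is large enough, then $a_1$ is nonzero on $H[g]$.
\end{prop}

\begin{proof}
We work over $C$, and trivialise $\bZ_p(1)$. The Hodge--Tate map $x:\bT\to\widehat{\omega}=\omega\otimes\widehat{\cO}$ is a section of $\cA_1\hot\widehat{\omega}$. On the Tate curve it is, up to sign, the coordinate $x$ times the canonical differential. For an isogeny $\phi$ we have $\phi^*x=\deg(\phi)\,x$.

Let $(v^0,v^1)$ be a basis of $\bT$ with $v^0$ lifting $v_{r_0}$. Over $Z$, the $(p-1)$-th powers of $x(v^1)$ and of $A$ both reduce to the Hasse invariant. Choose a connected strict neighbourhood $Z'$ of $Z$, defined by a bound on the Hasse invariant, on which $h$ converges and $|(A/x(v^1))^{p-1}-1|\leq|p|^{1/2}$ for all such bases. It is stable under the Hecke correspondences. At infinite level, the locus $x(v^0)=0$ lies over the closure of $Z$ \cite[\S III.3]{Sch2}. By quasi-compactness we can fix $r$ so that the locus $|x(v^0)|\leq|p^{r-1}x(v^1)|$ in $X_r$ lies over $Z'$. On the locus $W'$ defined by the opposite inequality, $x$ is invertible on $\mathfrak{B}$. The set $W'$ and the preimage of $Z'$ cover $X_r$.

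Put $\cA^\sharp=\cA_{1-k'}$ if $k'\geq2$, and $\cA^\sharp=\cA_0\oplus L\log\langle v,v^1\rangle$ if $k'=1$, where $\langle\,,\rangle$ is the Weil pairing. Define $\mathcal{Q}$ by the exact sequence
\begin{equation}\label{eq:Q}
0\longrightarrow\cA_{-k'}\hot\widehat{\cO}\xrightarrow{\ x\ }\cA^\sharp\hot\widehat{\omega}\longrightarrow\mathcal{Q}\longrightarrow0.
\end{equation}
Over $W'$, the sheaf $\mathcal{Q}$ is zero if $k'\geq2$; if $k'=1$, the coefficient of the logarithm identifies it with $\widehat{\omega}$. Over $Z'$, put $y=\langle v,v^1\rangle/x(v^1)$. This is an invertible local section of $\cA_1\hot\widehat{\omega}^{-1}$, and changing $v^1$ changes it by a multiple of $x$. Hence
\[
\Psi=\begin{cases}h\,y^{1-k'}&\textrm{if $k'\geq2$},\\ g^\flat\log(Ay)+h&\textrm{if $k'=1$}\end{cases}
\]
is a well-defined section of $\mathcal{Q}$ over $Z'$. It extends to $X_r$, by $0$ or by $g^\flat$ on $W'$. Let $\Xi\in H\hot C$ be its image under the connecting map of \eqref{eq:Q}.

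We check that $\Xi$ satisfies \eqref{eq:eigen}. The class $\sT_\ell\Xi$ is the image of $\ell^{-1}\sT_\ell\Psi$. For the isogenies $\phi$ in $\sT_\ell$ we have $\phi^*y\equiv y\bmod x$. To see this, use $\phi(v^1)$ as second basis vector if $\ell\neq p$; if $\ell=p$, let $v^1$ generate $\ker\phi$ modulo $p$, and use $\phi(v^1)/p$. So for $k'\geq2$ we have $\ell^{-1}\sT_\ell\Psi=(T_\ell h)y^{1-k'}$, and \eqref{eq:eigen} follows from Lemma~\ref{lem:oc} and the $q$-expansion of $h$.

For $k'=1$ and $\ell\nmid Mp$, the section $\ell^{-1}\sT_\ell\Psi-a_\ell(g)\Psi$ has no logarithmic term, and is a form of weight one on $Z'$. The value of $\Psi$ at the canonical Tate point is $\Psi(q)=\frac12(\log\theta)g^\flat$. So the $q$-expansion of this form is
\[
U_\ell\Psi(q)+\epsilon_g(\ell)\bigl(\Psi(q^\ell)+\log(\ell)g^\flat(q^\ell)\bigr)-a_\ell(g)\Psi(q)=\tfrac12a_\ell(g)\log(\ell)\,g^\flat.
\]
In the same way $\sT_\ell\Psi=0$ for $\ell\mid Mp$, and $\langle d\rangle\Psi=\epsilon_g(d)(\Psi+\log(d_p)g^\flat)$. The connecting map kills $g^\flat$, which is a global section of the middle term of \eqref{eq:Q}. Thus \eqref{eq:eigen} holds in this case too.

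At the canonical Tate point, the class $\Xi$ is represented up to sign by the cocycle on $N$ with values $h\,((y-\beta x)^{1-k'}-y^{1-k'})/x$, or $g^\flat\log(1-\beta x/y)/x$ if $k'=1$. Its value at $e_\mu$ is $(k'-1)\beta h$, or $-\beta g^\flat$. Hence $a_1(\Xi)\neq0$. Since $C$ has a topological basis over $L$, the eigenspace \eqref{eq:eigen} in $H\hot C$ is $H[g]\hot C$, and the result follows.
\end{proof}

By Lemma~\ref{lem:H}, we may fix a copy of $V_0$ in $H[g]$ on which $a_1\neq0$, and with it a class
\[
\xi\in\rH^1(Y_r,\cA_{-k'}\otimes V_0^*)
\]
satisfying \eqref{eq:eigen}. The filtration on $D=\bD_{\rm dR}(V_0^*)$ has its jumps at $0$ and $k'-1$. A basis adapted to it gives
\begin{equation}\label{eq:split}
V_0^*\otimes\bB_{\rm dR}^+\cong\bB_{\rm dR}^+\oplus t^{1-k'}\bB_{\rm dR}^+.
\end{equation}

\subsection{Restriction to Tate annuli}

\begin{lem}\label{lem:local}
At a generic Tate point, after shrinking, there is $G\in\cO(U)\otimes D$ such that
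\[
\xi=x^{-k'}G\cdot\log\chi\qquad\textrm{in}\quad\rH^1(U,\cA_{-k'}\hot V_0^*\otimes\bB).
\]
Here $G$ is viewed as a function of $z$ by \eqref{eq:OB}.
\end{lem}

\begin{proof}
After shrinking, $x$ is invertible on the ball. Then $\cA_{-k'}=x^{-k'}\cA_0$, and $\cA_0$ consists of the analytic functions of $z$ on a disc. Use \eqref{eq:split} and filter by powers of $t$. Since $\cO(U)$ lifts to invariants by \eqref{eq:OB}, it suffices to show the following: after shrinking, a class in $\rH^1(\mathcal{G},\cA_0\hot R_\infty(i))$ becomes zero if $i\neq0$, and lies in $\cO(U)\log\chi$ if $i=0$.

Let $\cA_0'$ be the space of functions on a strictly smaller disc. Shrink $\mathcal{G}$ until a generator $\nu$ of $N$ acts on the unit balls of $\cA_0$ and $\cA_0'$ trivially modulo $p^2$. Write $R_\infty=R_\infty^N\oplus R'$, where $R'$ is spanned by the monomials in $q$ on which $\nu$ acts by a root of unity $\neq1$. Then $\nu-1$ is invertible on $\cA_0'\hot R'$. On $\cA_0\hot R_\infty^N$ and $\cA_0'\hot R_\infty^N$, it is $\partial_z$ times an invertible operator. An analytic function has a primitive on any smaller disc, so our class becomes trivial on $N$ with coefficients in $\cA_0'\hot R_\infty(i)$. By inflation-restriction it comes from $\rH^1(\Gamma,R_\infty^N(i))$. This group is $0$ or $\cO(U)\log\chi$ by Tate's theorem \cite{Tate}.
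\end{proof}

\begin{lem}\label{lem:nonzero}
There is a generic Tate point at which $G\neq0$.
\end{lem}

\begin{proof}
We start at the canonical Tate point. Let $B$ be the ring $\bB_{\rm dR}^+$ of the completion of $K(\mu_{p^\infty})$. Project $\xi$ to a summand $t^{-e}\bB_{\rm dR}^+$ of \eqref{eq:split}, where $e\in\{0,k'-1\}$, reduce modulo $t\bB_{\rm dR}^+$, and take the coefficient of $[q]$. We get a cocycle $\mathsf{c}$ on $\mathcal{G}$ with values in
\[
\mathcal{M}=\cA_{-k'}\hot(t^{-e}B/tB)\,[q].
\]
The functions $x^iy^{-k'-i}$, $i\geq0$, form an orthogonal basis of $\cA_{-k'}$. The group $\Gamma$ acts on $x^iy^{-k'-i}t^{i'}$ by $\chi^{k'+i+i'}$, and $k'+i+i'\geq1$ for $i'\geq-e$. Take $\Gamma$ small, with generator $\gamma$. By Tate's estimates, $\gamma-1$ is invertible on the $i$-th summand of $\mathcal{M}$, and the norm of its inverse grows at most polynomially in $i$. So after shrinking the ball we may assume that $\mathsf{c}$ vanishes on $\Gamma$.

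A small element of $N$ acts on $\mathcal{M}$ as $\exp(\beta\nabla_N)$, with $\nabla_N=t-x\partial_y$. After shrinking $N$, we therefore have $\mathsf{c}=\frac{\exp(\beta\nabla_N)-1}{\nabla_N}\,\alpha$ on $N$, for a unique $\alpha\in\mathcal{M}$. Since $\mathsf{c}$ vanishes on $\Gamma$, we have $\gamma\alpha=\chi(\gamma)\alpha$. Comparing with the characters above, $\alpha=0$ unless $e=k'-1$, and then
\[
\alpha=a\,y^{-k'}t^{1-k'}[q],\qquad a\in K.
\]
Because $a_1\neq0$ on $V_0$, we can choose the summand so that $a\neq0$.

Now shrink at a generic Tate point inside this ball, where $\nabla_N=t-\partial_z$. Then $\alpha=\nabla_N\varphi$ with
\[
\varphi=-a\,x^{-k'}[q]\,e^{tz}\int e^{-tz}(tz)^{-k'}\,t\,dz,
\]
the integral being taken term by term. Every term is a power of $tz$, hence $\Gamma$-invariant, except for $(-1)^{k'-1}\log(z)/(k'-1)!$. So $\mathsf{c}$ is cohomologous to a nonzero multiple of $x^{-k'}[q]\log\chi$. This class stays nonzero after any shrinking: the $N$-invariants of $\mathcal{M}$ are $x^{-k'}[q]e^{tz}\cdot t^{-e}B/tB$, and $\log\chi\neq0$ in $\rH^1(\Gamma,t^{-e}B/tB)$.
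\end{proof}

\section{Beilinson--Flach elements}\label{sec:BF}

\subsection{Definition of the classes}

Choose a prime $c\neq p$ with
\begin{equation}\label{eq:c}
c\equiv1\pmod{M_0},\qquad a_c(f)\neq c^{k-s}a_c(g).
\end{equation}
There are infinitely many, since $V_f$ and $V_g(s-k)$ have different Hodge--Tate weights, and so are not isomorphic over $\bQ(\mu_{M_0})$. We use the same $c$ for almost all $p$.

For a subgroup $C_0\subset E$ of order $c$, let $\vartheta=\vartheta_{E,C_0}$ be the unique function on $E$ with divisor $c(0)-C_0$ that is fixed by the norm under multiplication by every integer prime to $c$. It is constructed exactly as in \cite[Prop.~1.3]{Kato}. By uniqueness, it satisfies the distribution relation
\begin{equation}\label{eq:dist}
\phi_*\vartheta_{E,C_0}=\vartheta_{E',\phi(C_0)}
\end{equation}
for every isogeny $\phi:E\to E'$ of degree prime to $c$. Its $b$-th logarithmic derivative at a torsion point $R\notin C_0$ is a modular form $e^{(b)}(R)$ of weight $b$. Up to a nonzero constant, it equals
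\begin{equation}\label{eq:Eis}
c\,E^{(b)}(E,R)-\phi^*E^{(b)}(E/C_0,\phi R),
\end{equation}
where $\phi:E\to E/C_0$, and $E^{(b)}(\mathbf{C}/\Lambda,R)=\sum_{\lambda\in\Lambda}(R+\lambda)^{-b}$ with Hecke summation \cite[\S II.3.1]{dS}.

Let $Y(1)_n$ classify quadruples $(E,P,v_n,C_0)$. For a prime $\ell\nmid cMp$, let $Y(\ell)_n$ classify in addition two subgroups $C_1,C_2$ and a point $Q$, all of order $\ell$, with $C_1,C_2,\langle Q\rangle$ distinct. Division by $C_i$ gives a map $\pi_i:Y(\ell)_n\to Y(1)_n$. The Weil pairing of the components of $Q$ in $C_1\oplus C_2$ makes $Y(\ell)_n$ a geometrically connected curve over $\bQ(\mu_\ell)$. Let $m\in\{1,\ell\}$, with $Q=0$ and $\pi_i={\rm id}$ if $m=1$. We always identify the Tate modules of curves related by a given isogeny of degree prime to $p$.

Let $\xi(m)$ be the pullback of $\xi$ to $Y(m)_r$ through the isogeny $\phi_m:E\to E/(C_0+C_2)$, where $C_2=0$ if $m=1$. Put $R_n=p^{-n}(P+Q)+v_n$. By \eqref{eq:dist}, the units $\vartheta(R_n)$ on $Y(m)_n$ are norm-compatible. Their Kummer classes define
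\[
u\in\rH^1\bigl(Y(m)_r,\bZ_p[\![\mathfrak{B}]\!](1)\bigr).
\]
The gradient is a map $\mathfrak{d}:\cA_i\to\cA_{i-1}\otimes\bT(-1)$, and the tautological vector $v$ lies in $\cA_1\otimes\bT$. They give a bounded map
\[
\iota=v^{k-2-j}\mathfrak{d}^j:\cA_{-k'}\longrightarrow\cA_{-b}\otimes\Sym^{k-2}\bT(-j).
\]
Integrating functions against measures, we obtain
\[
\iota\xi(m)\cup u\in\rH^2(Y(m)_r,W(1)),\qquad W:=\Sym^{k-2}\bT(-j)\otimes V_0^*.
\]

Let $\bar f$ be the conjugate newform. The trace to level $N_f$, followed by the projection to the eigenspace of $\bar f$, is a map
\[
{\rm pr}:\rH^1\bigl(Y(1)_{r,\overline{\bQ}},\Sym^{k-2}\bT(1)\bigr)\otimes L\longrightarrow V_{\bar f}(k-1)=V_f^*.
\]
On forms of weight $k$ it induces the functional $\lambda$ that gives the coefficient of $\bar f$ in the trace. Pushing $\iota\xi(m)\cup u$ forward along $\pi_1$ to $Y(1)_r\otimes\bQ(\mu_m)$ and applying ${\rm pr}$, we get
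\[
\bz_m\in\rH^1(\bQ(\mu_m),V^\dagger).
\]
The denominators in this construction come from $\xi$, $\iota$ and ${\rm pr}$, so they do not depend on $m$. After scaling $\xi$, the classes $\bz_m$ have coefficients in $T^\dagger$. They are unramified at the primes not dividing $mM_0p$, because $V^\dagger(-1)$ has positive weight and so has no Frobenius invariants.

\subsection{Explicit reciprocity law}

The bundle $\Fil^0\bD(W)$ is a sum of two bundles of nearly holomorphic forms, of degrees at most $j$ and $j+k'-1\leq k-2$. Therefore $\Hol$ identifies the quotient in \eqref{eq:H2} with $\omega^k\otimes D$. In the same way, the dual exponential of a class in $\rH^2(Y(m)_{r,K},W(1))$ is a modular form of weight $k$ with coefficients in $D$.

\begin{thm}\label{thm:ERL}
There is a nonzero $d\in D\otimes K$, independent of $m$, such that
\[
\exp^*(\iota\xi(m)\cup u)=m^{-k'}\Hol\bigl(\phi_m^*g^\flat\cdot\delta^{j'}e^{(b)}(R_r)\bigr)\otimes d.
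\]
\end{thm}

\begin{proof}
\emph{Step 1: the local formula.} Let $\xi'$ be any pullback of $\xi$ to $Y(m)_r$ through an isogeny of degree prime to $p$. At a generic Tate point, write $\xi'=x^{-k'}G'\log\chi$ as in Lemma~\ref{lem:local}, on a ball of level $n$. Form $\iota\xi'\cup u$ on $Y(m)_n$, using the measure on this smaller ball. We claim that on $U$
\begin{equation}\label{eq:localERL}
\exp^*(\iota\xi'\cup u)=\pm p^{-nb}\Hol\bigl(G'\cdot\delta^{j'}e^{(b)}(R_n)\bigr).
\end{equation}

In the coordinates $(x,z)$ we have $\pm\mathfrak{d}=e_\mu\partial_x-x^{-1}\omega_0\partial_z$. Since $\partial_z\omega_0=e_\mu$, and $\partial_z=t\theta$ on $\cO(U)$, comparison with \eqref{eq:delta} gives
\[
\iota\xi'=\pm x^{-b}\,\delta^jG'\cdot\log\chi.
\]
Here $\delta^jG'\in\Fil^0\bD(W)$. By \eqref{eq:OB} it is an invariant section of $\cP'\otimes W\otimes\bB$, where $\cP'\subset\cP$ is the space of polynomials of some bounded degree.

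Integrating $x^{-b}\cP'$ against $u$ gives a class in $\rH^1(U,\cP'^*(1))$. The local system $\cP'^*$ is a symmetric power of $\bT$. So $\Fil^1\bD(\cP'^*)=0$, and $\Fil^0\bD(\cP'^*)$ is generated by the inclusion $\cP'\to\cO\bB_{\rm dR}$. By \eqref{eq:H1}, our class is this inclusion times $\mathcal{E}\,dq/q$ for some $\mathcal{E}\in\cO(U)$. Evaluating at $1\in\cP'$ shows that $\mathcal{E}\,dq/q$ is the image of $\int x^{-b}u\in\rH^1(U,\bQ_p(1))$. Hence the image of $\iota\xi'\cup u$ in \eqref{eq:H2} is the class of $\pm\delta^jG'\cdot\mathcal{E}\,dq/q$. Give $\mathcal{E}$ the weight $2-b$. Integration by parts and Bol's identity give
\[
\Hol(\delta^jG'\cdot\mathcal{E})=\pm\Hol(G'\cdot\delta^j\mathcal{E})=\pm\Hol(G'\cdot\delta^{j'}\theta^{b-1}\mathcal{E}).
\]

It remains to compute $\theta^{b-1}\mathcal{E}$. Write $\vartheta(q,w)$ for $\vartheta$ on the Tate curve $\mathbf{G}_m/q^{\bZ}$, and represent $R_n$ by $w_0=\zeta q^\alpha$, with $\zeta$ a root of unity. The points of level $n+a$ above $R_n$ form $p^a$ cosets of $\mu_{p^a}$. The $i$-th coset consists of the $p^a$-th roots of $w_0q^i$, and on it $x\equiv p^n(\alpha+i)\bmod p^{n+a}$. By \eqref{eq:dist}, the product of $\vartheta$ over this coset is $\vartheta(q^{p^a},w_0q^i)$. Therefore
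\[
\mathcal{E}=\pm\lim_{a\to\infty}\sum_{i=0}^{p^a-1}\bigl(p^n(\alpha+i)\bigr)^{-b}\,\theta\log\vartheta(q^{p^a},w_0q^i).
\]
Since $x\not\equiv0\bmod p^n$, we have $\alpha\notin\bZ_{(p)}$. The product expansion of $\vartheta$ then shows that its logarithmic derivatives in both variables are bounded at these points, uniformly in $a$ and $i$. So
\[
\theta^b\log\vartheta(q^{p^a},w_0q^i)=(\alpha+i)^b\bigl((w\partial_w)^b\log\vartheta\bigr)(q^{p^a},w_0q^i)+O(p^a).
\]
Summing over $i$ and using \eqref{eq:dist} again, we find $\theta^{b-1}\mathcal{E}=\pm p^{-nb}e^{(b)}(R_n)$. This proves \eqref{eq:localERL}.

\emph{Step 2: identification of $G$.} Step~1 does not involve $f$. We may therefore apply it with $(k,s)$ replaced by $(k'+1,k')$, and with $\xi'$ the pullback of $\xi$ to $Y(1)_r$ under the map forgetting $C_0$. Then $j'=0$ and $b=1$. At each generic Tate point, and for all large $n$, we get
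\[
G=\pm p^n\exp^*(\iota\xi'\cup u)/e^{(1)}(R_n).
\]
The denominator is not identically zero for large $n$, since ${\rm dlog}\,\vartheta$ has finitely many zeros on a given curve $E$. The right side is a meromorphic modular form of weight $k'$ on the connected curve $Y(1)_n$. The left side depends neither on $n$ nor on $C_0$. So there is a single meromorphic form $G$ on some $Y_n$, with coefficients in $D$, which represents $\xi$ at all generic Tate points.

Isogenies take generic Tate points to generic Tate points, and $\phi^*x=\deg(\phi)x$. By \eqref{eq:eigen}, the form $G$ has character $\epsilon_g$, satisfies $T_\ell G=a_\ell(g)G$ for $\ell\nmid Mp$, and is killed by $U_\ell$ for $\ell\mid Mp$. Its Laurent expansion at $\infty$ has no pole, since $T_\ell$ would increase the order of a pole. The Hecke relations now give $G=g^\flat\otimes d_0$, and $d_0\neq0$ by Lemma~\ref{lem:nonzero}.

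\emph{Step 3.} For $\xi'=\xi(m)$ we have $G'=(cm)^{-k'}\phi_m^*G$. Both sides of \eqref{eq:localERL} are thus modular forms on $Y(m)_n$. They agree on an annulus in each component, so they are equal. Now take the trace to level $r$. By \eqref{eq:dist}, the trace of $p^{-nb}e^{(b)}(R_n)$ is $p^{-rb}e^{(b)}(R_r)$. This gives the theorem, with $d=\pm c^{-k'}p^{-rb}d_0$.
\end{proof}

\subsection{Relation with $L$-values}

Let $S$ consist of $\infty$ and the primes dividing $cM_0p$. We say that a prime $\ell\notin S$ is \emph{$n$-admissible} if $\ell\equiv1\pmod{2Mp^{r+n}}$ and every prime in $S$ is a $p^n$-th power modulo $\ell$. Every place in $S$ then splits completely in the subfield $\bQ(\ell)\subset\bQ(\mu_\ell)$ of degree $p^n$. Let $\kappa_\ell\in\rH^1(\bQ(\ell),T^\dagger)$ be the corestriction of $\bz_\ell$, and put $\kappa_1=\bz_1$. Let
\[
H_f\subset H_p:=\rH^1(\bQ_p,T^\dagger)
\]
be the preimage of $\rH^1_f(\bQ_p,V^\dagger)$.

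\begin{prop}\label{prop:local}\hfill
\begin{itemize}
\item[(i)] $\res_p(\kappa_1)\notin H_f$.
\item[(ii)] For every admissible $\ell$ and $\sigma\in\Gal(\bQ(\ell)/\bQ)$, there is $a_{\ell,\sigma}\in L$ such that $\res_p(\sigma\kappa_\ell)=a_{\ell,\sigma}\res_p(\kappa_1)$ in $(H_p/H_f)\otimes L$.
\item[(iii)] For almost all $\mathfrak{P}$, all the $a_{\ell,\sigma}$ lie in $\scO$.
\end{itemize}
\end{prop}

\begin{proof}
(i) By Theorem~\ref{thm:ERL}, we must show that $\lambda\Hol(\phi_1^*g^\flat\cdot\delta^{j'}e^{(b)}(R_r))\neq0$. Insert \eqref{eq:Eis} and sum over $C_0$, noting that $\delta\phi_1^*=c^{-1}\phi_1^*\delta$. The first term gives $T_c$ acting on $g^\flat$, and the second gives $T_c$ acting on the whole product. Up to a nonzero constant, we obtain
\[
\bigl(a_c(g)-c^{s-k}a_c(f)\bigr)\cdot\bigl\langle g^\flat\cdot\delta^{j'}E^{(b)}(E,R_r),\,\bar f\bigr\rangle_{\rm Pet}.
\]
The first factor is nonzero by \eqref{eq:c}. By the Rankin--Selberg formula \cite[Thm.~2]{Shimura}, the second is a nonzero multiple of $L(f\otimes g,s)$ with its Euler factors at $Mp$ removed. The removed factors are finite and nonzero at $s$, by the bound in the proof of Lemma~\ref{lem:galois}(iii).

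(ii) By Theorem~\ref{thm:ERL}, all the dual exponentials lie on the line spanned by $\bar f\otimes d$. Now use (i) and Lemma~\ref{lem:galois}(iii).

(iii) Assume $p\nmid M_0$ and $p>k$. For a nearly holomorphic form of weight $k$ on $Y(m)_0\otimes\overline{\bQ}$, let $\Lambda$ be the sum of $\lambda\circ\pi_{1*}\circ\Hol$ over the components that lie above a given embedding of $\bQ(\ell)$. (For $m=1$ there is one component.) The operators $\sT_p$ and $\langle p\rangle$ permute these components, because $p$ splits in $\bQ(\ell)$. So $\Lambda$ is an eigenvector for both, with the eigenvalues of $\bar f$. Put
\[
g'=m^{-k'}\phi_m^*g_0,\qquad e'=\delta^{j'}e^{(b)}(P+Q).
\]
We claim that
\begin{equation}\label{eq:euler}
\exp^*\res_p(\sigma\kappa_m)=\mathcal{E}_p\cdot\Lambda(g'e')\cdot\bar f\otimes d,
\end{equation}
where $\mathcal{E}_p$ is independent of $m$ and $\sigma$.

The form $g'$ is an eigenform for $\sT_p$ and $\langle p\rangle$. Only one eigencomponent of $e'$ under $\langle p\rangle$ contributes to $\Lambda$, and by \eqref{eq:dist} that component is an eigenform for $\sT_p$. None of the eigenvalues depends on $m$ or $\sigma$. For $i,i'\geq0$ put
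\[
S_{i,i'}=\Lambda\Bigl(\sum\psi_i^*g'\cdot\psi_{i'}^*e'\Bigr),
\]
where the sum runs over the cyclic subgroups of $E$ of order $p^{\max(i,i')}$, and $\psi_i$ is the quotient by the part of order $p^i$. Each $S_{i,i}$ is obtained by applying a Hecke operator to $g'e'$, so it is a universal multiple of $S_{0,0}$. For $i'\geq i$, the Hecke relation for $e'$ expresses $S_{i,i'+1}$ in terms of $S_{i,i'}$ and $S_{i,i'-1}$, the last term being absent if $i'=0$. The relation for $g'$ does the same with the indices exchanged. By induction on $i+i'$, every $S_{i,i'}$ is a universal multiple of $S_{0,0}$.

Now $m^{-k'}\phi_m^*g^\flat$ is a universal combination of the $\psi_i^*g'$, $i\leq2$, for the subgroup generated by $v_2$. By \eqref{eq:dist}, the sum of $\delta^{j'}e^{(b)}(R_r)$ over the points $v_r$ that give this subgroup is a universal combination of $\psi_1^*e'$ and $\psi_2^*e'$, up to diamond operators. So Theorem~\ref{thm:ERL} gives \eqref{eq:euler}.

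By (i), $\mathcal{E}_p\neq0$. Hence $a_{\ell,\sigma}$ is the quotient of the values of $\Lambda(g'e')$ for $m=\ell$ and $m=1$. Up to a root of unity, the second is a nonzero algebraic number independent of $\mathfrak{P}$. The form $\pi_{1*}\Hol(g'e')$ is integral away from $k!\,c\ell M_0$, and lies in the fixed space of forms of weight $k$ on $Y(1)_0$. On that space $\lambda$ is integral for almost all $\mathfrak{P}$. This proves (iii).
\end{proof}

\subsection{The norm relation}\label{subsec:norm}

\begin{prop}\label{prop:norm}
If $\ell$ is $n$-admissible, then ${\rm cor}(\kappa_\ell)=P_\ell\,\kappa_1$ in $\rH^1(\bQ,V^\dagger)$, where $P_\ell\in\scO$ and
\[
P_\ell\equiv-(a_\ell(f)-a_\ell(g))^2\equiv-\det({\rm Fr}_\ell-1\,|\,V)\pmod{p^n}.
\]
\end{prop}

\begin{proof}
First take the norm of $u$ along the map that forgets $Q$. The point $Q$ runs over $E[\ell]\smallsetminus(C_1\cup C_2)$. By inclusion-exclusion and \eqref{eq:dist}, the norm is
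\[
u_E+\langle\ell\rangle u_E-u_{E/C_1}-u_{E/C_2},
\]
where $u_{E'}$ is the pullback of the class $u$ on $Y(1)_r$ through $E'$. The class $\xi(1)$ is evaluated at $E/C_2$, and ${\rm pr}$ is applied at $E/C_1$.

The operator $\sT_\ell$ and its transpose act on ${\rm pr}$ and on $\xi(1)$ by $a_\ell(f)$ and $a_\ell(g)$, up to powers of $\ell$. The operator $\langle\ell\rangle$ acts on both by powers of $\ell$, so it acts in the same way on $u$ inside ${\rm pr}(\iota\xi(1)\cup u)$. Isogenies of degree $\ell$ commute with $\iota$ up to powers of $\ell$. Finally, \eqref{eq:dist} gives $\sT_\ell u=\langle\ell\rangle u+\ell u$. Hence each of the four terms contributes an $\scO$-multiple of $\kappa_1$, which we compute modulo $\ell-1$.

For each of the first two terms, sum over all pairs $(C_1,C_2)$ and subtract the pairs with $C_1=C_2$. This gives $a_\ell(f)a_\ell(g)-2$. For the third term, $E/C_2$ runs over the quotients of $E/C_1$ by the cyclic subgroups of order $\ell^2$, which gives $a_\ell(g)^2-2$. In the same way, the fourth gives $a_\ell(f)^2-2$. The total is $-(a_\ell(f)-a_\ell(g))^2$. The last congruence follows from the identity $\det(A\otimes A'-1)=({\rm tr}A-{\rm tr}A')^2$ for $A,A'\in{\rm SL}_2$.
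\end{proof}

The torsion in $\rH^1(\bQ,T^\dagger)$ is finite. After scaling $\xi$ once more, the relation holds with coefficients in $T^\dagger$.

\section{Descent}\label{sec:descent}

In this section we use only Lemma~\ref{lem:galois} and Propositions~\ref{prop:local} and~\ref{prop:norm}. We write $G_S$ for the Galois group of the maximal extension of $\bQ$ unramified outside $S$.

\subsection{Tame heights}

Let $\ell$ be $n$-admissible. Fix an isomorphism $\psi:\Gal(\bQ(\ell)/\bQ)\cong\bZ/p^n$, and identify the group ring over $\scO$ with a quotient of $\scO[X]$, on which $G_\bQ$ acts by $(1+X)^\psi$. This action is trivial on the decomposition groups at $S$. By Shapiro's lemma, $\kappa_\ell$ is a class over $\bQ$ with coefficients in the tensor product of $T^\dagger$ with this ring. Its reduction modulo $X$ is $P_\ell\kappa_1$.

\begin{lem}\label{lem:height}
Let $R$ be a quotient of $\scO/p^n$. Let $\bx,\by$ be cocycles on $G_S$ with values in $T^\dagger\otimes R$ and $T\otimes R$, and let $B:G_S\to R(1)$ be a cochain with $dB=\bx\cup\by$. Suppose that
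\begin{itemize}
\item $\bx$ and $\by$ vanish at a Frobenius element $\tau$ at $\ell$;
\item the class of $\bx$ lifts to $\rH^1(G_{S\cup\{\ell\}},T^\dagger\otimes R[X]/X^2)$, and at each $v\in S$ the coefficient of $X$ in the restriction of the lift is orthogonal to $\by$.
\end{itemize}
Then $B(\tau)=0$.
\end{lem}

\begin{proof}
Write the lift as $\bx+X\bx'$, so that $d\bx'=-\psi\cup\bx$. Then $\bx'\cup\by-\psi\cup B$ is a $2$-cocycle with values in $R(1)$, and the sum of its local invariants is zero. The invariants outside $S\cup\{\ell\}$ vanish. Those at $S$ vanish by hypothesis, since $\psi$ is zero there. At $\ell$ the cocycle is $-\psi\cup B$, where $B$ is an unramified homomorphism and $\psi$ is totally ramified. Its invariant is a unit times $B(\tau)$.
\end{proof}

Let $\cN\subset G_S$ be the subgroup acting trivially on the coefficients of $\bx$ and $\by$ and on $\mu_{2Mp^\infty}$. Suppose $\bx$ and $\by$ vanish at the element $\tau_0$ of Lemma~\ref{lem:galois}, and consider
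\begin{equation}\label{eq:tau}
\tau=\tau_0\prod_i[\sigma_i,\sigma_i']^{n_i},\qquad\sigma_i,\sigma_i'\in\cN,\quad n_i\in\bZ.
\end{equation}
Then $\bx$ and $\by$ vanish at $\tau$. The relation $B(\sigma\sigma')=B(\sigma)+B(\sigma')-\langle\bx(\sigma),\by(\sigma')\rangle$ on $\cN$ gives
\begin{equation}\label{eq:comm}
B(\tau)=B(\tau_0)+\sum_in_i\bigl(\langle\bx(\sigma_i'),\by(\sigma_i)\rangle-\langle\bx(\sigma_i),\by(\sigma_i')\rangle\bigr).
\end{equation}
Moreover, $\tau$ fixes $\mu_{2Mp^\infty}$ and the $p$-power roots of the primes in $S$. By Chebotarev's theorem, for every $n$, the image of $\tau$ in any given finite quotient of $G_S$ is the Frobenius at an $n$-admissible prime.

\subsection{Finiteness at every prime}

\begin{prop}\label{prop:rational}
For every $\mathfrak{P}$ we have $\rH^1_f(\bQ,V)=0$.
\end{prop}

\begin{proof}
Suppose $\by$ is a nonzero class in this group, and put $\bx=\kappa_1$. Since $\tau_0-1$ is invertible on $V$ and $V^\dagger$, we can represent both classes by cocycles vanishing at $\tau_0$. By Lemma~\ref{lem:galois}(iii), $\by$ is trivial at the places $v\neq p$. By global reciprocity, $\bx$ and $\by$ are then orthogonal at $p$, and so $\bx\cup\by=0$ in $\rH^2(G_S,L(1))$. Multiply $\by$, and all the classes $\kappa_m$, by a power of $p$. We may then assume that the cocycles are integral, that $\by$ is trivial in $\rH^1(\bQ_v,T)$ for $v\in S\smallsetminus\{p\}$, and that $\bx\cup\by=dB$ with $B$ valued in $\scO(1)$.

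By Proposition~\ref{prop:local}(ii), each $\res_p(\sigma\kappa_\ell)$ is orthogonal to $\by$. Let $\tau$ be as in \eqref{eq:tau}, and let $\ell$ be an $n$-admissible prime whose Frobenius is close to $\tau$. Lemma~\ref{lem:height}, applied to $P_\ell\bx$, $\by$ and $P_\ell B$, shows that $\det(\tau_0-1\,|\,V)B(\tau)\equiv0\pmod{p^n}$. Since $n$ is arbitrary, $B(\tau)=0$.

By \eqref{eq:comm}, the $L$-span of the image of $(\bx,\by):\cN\to V^\dagger\oplus V$ is isotropic for the natural symplectic form. This span is a subrepresentation. It surjects onto both factors, because restriction to $\cN$ is injective by Lemma~\ref{lem:galois}(i). Being a proper subspace, it is the graph of an isomorphism $V^\dagger\cong V$, which takes the class $\bx$ to $\by$. Then $\res_p(\kappa_1)\in H_f$, contrary to Proposition~\ref{prop:local}(i).
\end{proof}

\subsection{Vanishing at almost all primes}

\begin{prop}\label{prop:integral}
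For almost all $\mathfrak{P}$ we have $\rH^1_f(\bQ,V/T)=0$.
\end{prop}

\begin{proof}
Assume that $p\geq11$, that the conclusions of Lemma~\ref{lem:galois}(ii) and Proposition~\ref{prop:local}(iii) hold, and that $\rH^0(\bQ_v,\bar T)=0$ for the primes $v\in S\smallsetminus\{p\}$. Take $\tau_0$ acting as $-1$ on $\bar T$.

Let $\Sigma\subset\rH^1(G_S,\bar T)$ be the $\varpi$-torsion of $\rH^1_f(\bQ,V/T)$. Its elements are trivial at $S\smallsetminus\{p\}$. The dual Selmer group $\Sigma^\dagger\subset\rH^1(G_S,\bar T^\dagger)$ consists of the classes whose restriction at $p$ lies in the image $\bar H_f$ of $H_f$. Both $\rH^1_f(\bQ_p,V)$ and $\rH^0(\mathbf{R},V)$ have dimension $2$, so the Greenberg--Wiles formula gives $\dim\Sigma=\dim\Sigma^\dagger$. Suppose that $\Sigma\neq0$.

\emph{Step 1: choice of Frobenius.} Let $\Sigma_1\supset\Sigma^\dagger$ be the space of classes in $\rH^1(G_S,\bar T^\dagger)$ that are orthogonal to $\Sigma$ at $p$. The cup product $\Sigma_1\times\Sigma\to\rH^2(G_S,\bF(1))$ is locally trivial, hence zero. Represent each class by its unique cocycle vanishing at $\tau_0$, and choose the cochains $B$ bilinearly. Each $\tau$ as in \eqref{eq:tau} then defines a pairing
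\[
B_\tau:\Sigma_1\times\Sigma\longrightarrow\bF.
\]
We claim that, given nonzero $\bx_0\in\Sigma_1$ and $\by_0\in\Sigma$, there is a $\tau$ such that $B_\tau$ is perfect on $\Sigma^\dagger\times\Sigma$ and $B_\tau(\bx_0,\by_0)\neq0$.

Since $\tau_0$ is central in $G_S/\cN$ and acts as $-1$, restriction to $\cN$ is injective. If $\bar T^\dagger\not\cong\bar T$, the image of $\cN$ therefore spans ${\rm Hom}(\Sigma_1,\bar T^\dagger)\oplus{\rm Hom}(\Sigma,\bar T)$. The commutator terms in \eqref{eq:comm} then span all pairings on $\Sigma_1\times\Sigma$. If $\bar T^\dagger\cong\bar T$, we identify the two, and the image of $\cN$ spans ${\rm Hom}(\Sigma_1+\Sigma,\bar T)$. The pairing on $\bar T$ is alternating, so the commutator terms span the restrictions of all symmetric forms on $\Sigma_1+\Sigma$.

In both cases the $\bF$-span contains a pairing that is perfect on $\Sigma^\dagger\times\Sigma$, and one that is nonzero on $(\bx_0,\by_0)$. So for suitable $\sigma_i,\sigma_i'$, the product
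\[
\det\bigl(B_\tau|_{\Sigma^\dagger\times\Sigma}\bigr)\cdot B_\tau(\bx_0,\by_0)
\]
is a nonzero polynomial in the $n_i$. Each commutator term has rank at most $8$, so this polynomial has degree at most $9$ in each variable. As $p\geq11$, it is nonzero at some integer point. This proves the claim.

\emph{Step 2: division by $\varpi$.} Write $\res_p(\kappa_1)\in\varpi^ae+H_f$, with $e\in H_p$ and $e\notin\varpi H_p+H_f$. Let $\tau$ be such that $B_\tau$ is perfect on $\Sigma^\dagger\times\Sigma$. Take $n$ so large that the group ring of $\bZ/p^n$ surjects onto $\scO[X]/(\varpi^{a+1},X^{a+2})$. Let $\ell$ be an $n$-admissible prime whose Frobenius is $\tau$ on all the cochains above. Then $P_\ell$ is a unit, and $\rH^1(\bQ_\ell,\bar T^\dagger)=0$.

For $i\leq a+1$ and $i'\leq a+2$, let $\Sigma(i,i')$ be the group of classes in
\[
\rH^1\bigl(G_{S\cup\{\ell\}},T^\dagger\otimes\scO[X]/(\varpi^i,X^{i'})\bigr)
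\]
whose restriction at $p$ lies in the image of $H_f[X]$. Thus $\Sigma(1,1)=\Sigma^\dagger$. Since $H_p/H_f$ is torsion-free, this local condition is cartesian \cite[Lem.~3.7.1]{MR}. So a class in $\Sigma(i,i')$ that vanishes modulo $\varpi$ comes from $\Sigma(i-1,i')$, and one that vanishes modulo $X$ comes from $\Sigma(i,i'-1)$.

By Lemma~\ref{lem:height}, the image of $\Sigma(1,2)\to\Sigma^\dagger$ lies in the kernel of $B_\tau$, and so it is zero. Applying this repeatedly, every class in $\Sigma(1,i')$ vanishes modulo $X^{i'-1}$. By induction on $i$, every class in $\Sigma(i,i')$ vanishes modulo $X^{i'-i}$.

By Proposition~\ref{prop:local}(iii), $\res_p(\kappa_\ell)$ lies in the image of $(\varpi^a\scO e+H_f)[X]$. So $\kappa_\ell$ defines a class in $\Sigma(a,a+2)$, which vanishes modulo $X^2$. Consequently, modulo $(\varpi^{a+1},X^2)$ we have
\[
\kappa_\ell=\varpi^a\tilde{\bx},\qquad\tilde{\bx}\in\rH^1\bigl(G_{S\cup\{\ell\}},\bar T^\dagger\otimes\bF[X]/X^2\bigr),
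\]
and $\res_p(\tilde{\bx})$ has coefficients in $\bF\bar e+\bar H_f$. The reduction of $\tilde{\bx}$ modulo $X$ is $P_\ell\bx_0$, where $\bx_0\in\rH^1(G_S,\bar T^\dagger)$ is the class with $\varpi^a\bx_0=\kappa_1$ modulo $\varpi^{a+1}$. This class is unique, because $\rH^0(\bQ,\bar T^\dagger)=0$, so it does not depend on $\ell$. It satisfies $\res_p(\bx_0)\in\bar e+\bar H_f$, and in particular it is nonzero.

\emph{Step 3.} By global reciprocity, $\bx_0\in\Sigma_1$. Hence $\bF\bar e+\bar H_f$ is orthogonal to $\Sigma$. Lemma~\ref{lem:height} applies to $\tilde{\bx}$, and gives $B_\tau(\bx_0,\Sigma)=0$. This holds for every $\tau$ such that $B_\tau$ is perfect on $\Sigma^\dagger\times\Sigma$, which contradicts Step~1.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thmA}}

Suppose first that $2s\geq k+k'-1$. The corank of $\rH^1_f(\bQ,V/T)$ is the dimension of $\rH^1_f(\bQ,V)$. So this group is finite for every $\mathfrak{P}$ by Proposition~\ref{prop:rational}, and it is zero for almost all $\mathfrak{P}$ by Proposition~\ref{prop:integral}.

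If $2s<k+k'-1$, put $s'=k+k'-1-s$. Then $V^*(1)=V_{\bar f}\otimes V_{\bar g}(s')$, and $L(\bar f\otimes\bar g,s')\neq0$ by the functional equation. So the first case applies to $V^*(1)$. Since $s$ is critical, Poitou--Tate duality gives
\[
\dim\rH^1_f(\bQ,V)=\dim\rH^1_f(\bQ,V^*(1))=0.
\]
By Flach's generalisation of the Cassels--Tate pairing \cite{Flach}, the finite groups $\rH^1_f(\bQ,V/T)$ and $\rH^1_f(\bQ,V^*(1)/T^*(1))$ are dual to each other for odd $p$. Hence the first vanishes for almost all $\mathfrak{P}$. \qed

\subsection{Proof of Corollaries~\ref{corB} and~\ref{corC}}

The function $L(f\otimes g,s)$ has no zeros with ${\rm Re}(s)\geq(k+k')/2$ \cite{Shahidi}. By the functional equation, it is nonzero at every noncentral critical integer. If $k\equiv k'\pmod2$, the centre is not an integer. This gives Corollary~\ref{corB}.

For Corollary~\ref{corC}, apply Shapiro's lemma. If $\psi$ does not factor through the norm, then ${\rm Ind}_{\mathcal{K}}^{\bQ}\psi$ is a Tate twist of the representation attached to a cuspidal theta series. The weight of this series differs from that of $f$, since a critical value exists. So Theorem~\ref{thmA} applies, with the two forms ordered by weight. If $\psi$ factors through the norm, then ${\rm Ind}_{\mathcal{K}}^{\bQ}\psi$ is a sum of two characters, and the result is \cite[Thm.~14.2]{Kato}. \qed

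\end{document}
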